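\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\T}{\mathbb T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Global smooth conjugacy in dimension three]{Periodic data determine the $C^\infty$ conjugacy class of an Anosov diffeomorphism of the three dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a topological conjugacy between two $C^\infty$ Anosov diffeomorphisms of $\T$ is a $C^\infty$ diffeomorphism whenever it preserves the eigenvalues at periodic points. No closeness to a linear map, domination or bunching is assumed. If the stable or the unstable Jacobian is not cohomologous to a constant, it is enough that these two Jacobians be preserved.
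\end{abstract}
\maketitle

\section{Introduction}

Let $f$ and $g$ be Anosov diffeomorphisms and let $h$ be a homeomorphism with
$$h\circ f=g\circ h.$$
If $h$ is a diffeomorphism, then $Df^n(x)$ and $Dg^n(h(x))$ have the same eigenvalues whenever $f^n(x)=x$. The periodic data problem asks for the converse. The converse holds on $\mathbb T^2$ by work of de la Llave, Marco and Moriy\'on \cite{MM,L}, and it fails on $\mathbb T^d$ for $d\ge4$ \cite{L}.

In dimension three, Gogolev and Guysinsky \cite{GG} proved that $h$ is $C^{1+\nu}$ when $f$ and $g$ are close to an automorphism with real spectrum or, more generally, are both absolutely partially hyperbolic. They left higher regularity open. The case where one of the maps is linear is now settled \cite{KS,G,DG}; see \cite{W} for higher dimensions. DeWitt and Gogolev \cite{DG} also obtained $C^{1+\nu}$ regularity when the periodic data are close to a constant simple spectrum.

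For two nonlinear maps, Gogolev and Rodriguez Hertz \cite{GRH} obtained $C^\infty$ regularity on an open dense subset of a neighborhood of an automorphism, provided its spectrum is complex, or real and sufficiently pinched. Marshall Reber and Pavez-Molina \cite{MP} completed the local picture for complex spectrum. They point out that $C^\infty$ regularity near an automorphism with real spectrum \cite[Problem 1.6]{GRH} remains open, and they ask whether every Anosov diffeomorphism of $\T$ is $C^\infty$ periodic data rigid. We show that the answer is yes.

\section{Formulation of the main result}

Throughout, smooth means $C^\infty$.

\begin{theorem}\label{t1}
Let $f$ and $g$ be smooth Anosov diffeomorphisms of $\T$ and let $h$ be a homeomorphism with $h\circ f=g\circ h$. Suppose that $Df^n(x)$ and $Dg^n(h(x))$ have the same eigenvalues whenever $f^n(x)=x$. Then $h$ is a smooth diffeomorphism.
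\end{theorem}

In particular, a $C^1$ diffeomorphism conjugating two such maps is smooth.

The \emph{Jacobian data} of $f$ are the numbers $|\det Df^n|_{E^s(x)}|$ and $|\det Df^n|_{E^u(x)}|$, where $f^n(x)=x$. We call them \emph{constant} if their $n$-th roots do not depend on $x$.

\begin{theorem}\label{t2}
Let $f$ and $g$ be smooth Anosov diffeomorphisms of $\T$ and let $h$ be a topological conjugacy between them that preserves the Jacobian data. If these data are not constant, then $h$ is a smooth diffeomorphism.
\end{theorem}

\begin{remark}
The exception is necessary (compare \cite{GRH}). One can perturb an automorphism inside its unstable leaves, preserving the area of the leaves and changing the eigenvalues at a fixed point.
\end{remark}

\begin{remark}
The proofs use derivatives of high order. We make no claim about $C^2$ diffeomorphisms, which are allowed in the local results of \cite{GG,MP}.
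\end{remark}

\section{Scheme of the proof}

\emph{From now on $h$ preserves the Jacobian data.} Passing to inverses, we assume that $\dim E^u=2$. We freely replace $f$ and $g$ by iterates. A prime marks the object for $g$ that corresponds to an object for $f$.

By \cite{F,M} there is a conjugacy $h_f$ from $f$ to a hyperbolic automorphism $L$. Put $h_g=h_f\circ h^{-1}$. The characteristic polynomial of $L$ has no rational root, so it is irreducible. Hence the eigenvalues of $L$ are simple and every eigenline is dense in $\T$. We may assume that the real eigenvalues are positive.

Let $\mu$ be the stable eigenvalue of $L$ and $e^s$ an eigenvector. Define the stable flow
$$\phi_s(x)=h_f^{-1}(h_f(x)+se^s).$$
Then $f\phi_s=\phi_{\mu s}f$ and $h\phi_s=\phi'_sh$.

Given a fixed point $p$, we write $W=W^u(p)$ and normalize $h_f(p)=0$. Then $h_f$ identifies $W$ with the plane $E^u_L$, and we speak of \emph{linear coordinates} on $W$. These coordinates are only continuous. Write $\gamma\in\Z^3$ as $\gamma^u-s(\gamma)e^s$ with $\gamma^u\in E^u_L$. The stable holonomy $H_\gamma=\phi_{s(\gamma)}|_W$ maps $W$ to itself, and $fH_\gamma=H_{L\gamma}f$. In linear coordinates $H_\gamma$ is the translation by $\gamma^u$. Thus we have an action of $\Z^3$ on $W$ in which every orbit is dense. The orbit of $p$ is the set of points homoclinic to $p$.

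Choose metrics for which $f^{-1}$ and $g^{-1}$ contract unstable leaves by a factor $\theta<1$. Let $B(x)\subset W^u(x)$ be the disc of a small fixed radius about $x$, and put
\begin{gather*}
B_n(x)=f^{-n}B(f^nx),\qquad A^n(x)=Df^n|_{E^u(x)},\\
J_n(x)=|\det A^n(x)|,\qquad \mu_n(x)=\|Df^n|_{E^s(x)}\|.
\end{gather*}
Since $\dim E^u=2$ and $\dim E^s=1$,
\begin{equation}\label{key}
\|A^n(x)\|\le\theta^nJ_n(x),\qquad \mu_n(x)\|A^n(x)\|\le C\theta^n\Jac f^n(x).
\end{equation}

We use the Livshits theorem, density of periodic measures among invariant measures, and the following standard facts.

\begin{itemize}
\item[(F1)] The bundle $E^u$ is $C^1$ \cite{HPS}. Stable holonomies are absolutely continuous with locally bounded Jacobians. The functions $\mu_n$ and $J_n$ vary by a bounded factor on $B_n(x)$ and on stable segments of bounded length. Along unstable leaves, the derivatives of $f^{-n}$ of any given positive order are $O(\theta^n)$.
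\item[(F2)] Let $\omega_x$ be the area form on $W^u(x)$ whose density at $y$ is $\prod_{n\ge1}J_1(f^{-n}x)/J_1(f^{-n}y)$. It is smooth, and $h_*\omega_x=c(x)\omega'_{h(x)}$ with $c$ positive and continuous. Also, $h$ is uniformly smooth along stable leaves, with nonzero derivative. These facts follow from the correspondence of SRB measures \cite{PS,L}.
\item[(F3)] A map that is uniformly smooth along stable leaves and along unstable leaves is smooth \cite{J}.
\item[(F4)] There are global smooth \emph{normal coordinates} $(t,u)$ on $W$ in which $f$ is linear or has the resonant form $(\lambda t,\Lambda u+c_0t^k)$, with $\Lambda=\lambda^k$ and $k\ge2$ \cite{S}. In all cases $\lambda\le\Lambda$ denote the moduli of the unstable eigenvalues at $p$. When $\lambda<\Lambda$ we pass to an even iterate and take $Df(p)|_{E^u}=\operatorname{diag}(\lambda,\Lambda)$.
\end{itemize}
We give the monomial $t^iu^j$ the \emph{weight} $\lambda^{-i}\Lambda^{-j}$. Composition with $f^{-1}$ preserves the span of the monomials of a given weight, and its eigenvalues on that span have modulus equal to the weight.

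The first lemma reduces the problem to a small piece of one leaf.

\begin{lemma}\label{l1}
Suppose that for every $N$ there are a point $z$ and a $C^N$ map $\kappa$ from a neighborhood of $z$ in $W^u(z)$ to $W^u_g(h(z))$ such that
$$\sup_{B(f^nz)}d^u(g^n\kappa f^{-n},h)\to0\qquad(n\to\infty).$$
Then $h$ is a smooth diffeomorphism. In particular this holds if, for every $N$, the map $h$ is $C^N$ on some open piece of some unstable leaf.
\end{lemma}

Let $b$ be a linear functional on $E^u_L$. Define $b_x$ on $W^u(x)$ by $b_x(y)=b(v)$, where $h_f(y)=h_f(x)+v$ and $v\in E^u_L$.

\begin{lemma}\label{l2}
Let $\rho$ be a nonconstant polynomial in normal coordinates on $W$. Suppose that all the functions $\rho\circ f^m\circ H_\gamma$, $m\in\Z$, $\gamma\in\Z^3$, are constant on one nondegenerate arc. Then $\rho$ is a function of $b_p$, where $\ker b$ is an eigenline of $L$. The functions $b_x$ are smooth, uniformly in $x$ on $B(x)$, and have no critical points.
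\end{lemma}

We use the matching functions of \cite{GRH}. A \emph{matching pair} consists of a \emph{nonconstant smooth} function $\rho$ on a connected open subset $U$ of an unstable leaf and a smooth function $\rho'$ on $h(U)$ such that $\rho=\rho'\circ h$.

\begin{lemma}\label{l3}
If the Jacobian data are not constant, then there is a matching pair.
\end{lemma}

\begin{lemma}\label{l4}
If there is a matching pair, then $h$ is a smooth diffeomorphism.
\end{lemma}

These two lemmas give Theorem~\ref{t2}. As in \cite{GRH}, the pair comes from the periodic cycle functionals of Katok and Kononenko \cite{KK}. In \cite{GRH} a bunching assumption makes these functionals $C^1$. We show instead that \eqref{key} always places them in the Sobolev space $W^{1,1}_{\rm loc}$, and that this suffices.

When the Jacobian data are constant, the maps $H_\gamma$ are $C^1$. Only in this case do we need the individual eigenvalues.

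\begin{lemma}\label{l5}
Suppose that $h$ preserves the eigenvalues at periodic points, the Jacobian data are constant, and there is no matching pair. Then either $h_f$ and $h_g$ are smooth diffeomorphisms, or the following holds for an iterate. There are a fixed point $p$ with $\lambda<\Lambda$ and smooth coordinates on $W$ and $W'$ in which $f=g=\operatorname{diag}(\lambda,\Lambda)$ and
\begin{equation}\label{same}
DH'_\gamma(h(z))=DH_\gamma(z),\qquad \gamma\in\Z^3,\ z\in W.
\end{equation}
\end{lemma}

\begin{lemma}\label{l6}
In the second alternative of Lemma~\ref{l5}, $h_f$ and $h_g$ are also smooth diffeomorphisms.
\end{lemma}

Theorem~\ref{t1} follows. Suppose that $h$ is not a smooth diffeomorphism. By Lemma~\ref{l4} there is no matching pair, so by Lemma~\ref{l3} the Jacobian data are constant. By Lemmas~\ref{l5} and~\ref{l6}, $h=h_g^{-1}\circ h_f$ is a smooth diffeomorphism, a contradiction.

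Lemmas \ref{l1}--\ref{l6} are proved in Sections 4.1--4.6, in this order.

\section{Proof of Theorems 1 and 2}

\subsection{Estimates for high derivatives}

Both estimates below rest on the contraction of high derivatives, which also underlies de la Llave's bootstrap \cite{L}.

\begin{claim}\label{LY}
Let $K>1$. For every large $N$ there is $C$ with the following property. Let $\rho_0$ be a smooth function or $1$-form on $B(x)$, and let $\rho_i$ be its push-forward by $f^i$, restricted to $B(f^ix)$. Then
$$\|\rho_n\|_{C^N}\le CK^{-n}\|\rho_0\|_{C^N}+C\sum_{i=0}^nK^{i-n}\|\rho_i\|_{L^2}.$$
\end{claim}

\begin{proof}
Let $D_i=\sup|\nabla^N\rho_i|$. The chain rule gives $D_{i+1}\le\theta^ND_i+C\|\rho_i\|_{C^{N-1}}$. By interpolation, $\|\rho_i\|_{C^{N-1}}\le\varepsilon D_i+C_\varepsilon\|\rho_i\|_{L^2}$. Choose $N$ and then $\varepsilon$ so that $\theta^N+C\varepsilon<1/K$, and iterate.
\end{proof}

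\begin{proof}[Proof of Lemma~\ref{l1}]
Write $\kappa_n=g^n\kappa f^{-n}$ in exponential charts of the leaves at $f^nz$ and $h(f^nz)$, on a disc of small radius $r$. Then $\kappa_{n+1}=G_n\circ\kappa_n\circ F_n$, where $F_n$ and $G_n$ have uniformly bounded derivatives, $\|DF_n\|\le\theta_1<1$ and $\|DG_n\|\le M$. Take $N$ with $M\theta_1^N<1/4$.

Given $\varepsilon>0$, uniform continuity of $h$ lets us choose $r$ so that $|\kappa_n|\le\varepsilon$ for all large $n$. Put $D_n=\sup|D^N\kappa_n|+\varepsilon r^{-N}$. The interpolation inequality on a disc gives
$$|D^j\kappa_n|\le C_N\varepsilon^{1-j/N}D_n^{j/N},\qquad 1\le j\le N,$$
where $C_N$ does not depend on $r$, by scaling.

Expand $D^N\kappa_{n+1}$ by the chain rule. The term containing $D^N\kappa_n$ is at most $D_n/4$. Every other term is bounded by a constant times a product $\prod_i|D^{j_i}\kappa_n|$ of one of two kinds. If $\sum j_i=N$, there are at least two factors and the product is $O(\varepsilon D_n)$. If $\sum j_i<N$, the product is $O(1+D_n^{1-1/N})$. For small $\varepsilon$ we obtain $D_{n+1}\le D_n/2+C$. Thus the maps $\kappa_n$ are bounded in $C^N$. Hence $h$ is $C^{N-1}$, with uniform bounds, on the disc of radius $r$ about every $\omega$-limit point of $z$.

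Such a disc contains a point with dense forward orbit. Repeat the argument at that point, with $\kappa=h$ and with $N-1$ in place of $N$. We find that $h$ is uniformly $C^{N-2}$ along all unstable leaves. Since $N$ is arbitrarily large, $h$ is smooth by (F2) and (F3). Its differential is invertible by (F2).
\end{proof}

\subsection{Level curves invariant under holonomy}

\begin{proof}[Proof of Lemma~\ref{l2}]
We work in linear coordinates. By density of $\{\gamma^u\}$, every translate of every $\rho\circ f^m$ is constant on the given arc. So the difference of any two points of the arc is a common period of the functions $\rho\circ f^m$. The common periods form a closed $L$-invariant subgroup of $E^u_L$, which is neither discrete nor the whole plane. Its identity component is an eigenline $\ker b$. Thus $\rho=R\circ b_p$, where $R$ is continuous and is not constant on any interval.

The functions $\rho\circ f^i$ span a finite dimensional space of functions of $b_p$. Let $b_p(y)=0$. Then $b_p$ is uniformly bounded on the discs $B(f^{-i}y)$, so $|\rho\circ f^i|\le CK_0^i$ on these discs. Apply Claim~\ref{LY} with a large $K$, starting at $f^{-n}y$, and let $n\to\infty$. This bounds $\|\rho\|_{C^N(B(y))}$ independently of $y$. Such points $y$ are dense in $\T$. Hence $R\circ b_x$ is uniformly smooth on $B(x)$ for all $x$.

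Moving $x$ in its leaf, we see that $R(b_x+a)$ is uniformly smooth near $x$ for all small $a$. The same is then true of $\int R(b_x+a)\chi(a)\,da$ for a smooth $\chi$ supported near $0$. Choose $\chi$ so that $\int R\,d\chi\ne0$. The integral is then a smooth local diffeomorphism of $\R$ applied to $b_x$. So $b_x$ is uniformly smooth.

Suppose that $db_x(x)=0$. Then $|db_x(y)|\le C\,d(x,y)$. As $a\to0$, the unbounded curve $\{b_x=a\}$ passes arbitrarily close to $x$. So the integral of $1/|db_x|$ over its intersection with any neighborhood $U$ of $x$ tends to infinity. By the coarea formula,
$$\varepsilon^{-1}\operatorname{area}\bigl(U\cap\{|b_x|<\varepsilon\}\bigr)\to\infty\qquad(\varepsilon\to0).$$
At a regular point this ratio is bounded for small $U$. Since $b_{\phi_sx}\circ\phi_s=b_x$, (F1) shows that the closed set $\{x:db_x(x)=0\}$ is saturated by stable leaves. It is not all of $\T$, so it is empty.
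\end{proof}

\subsection{Tame functions and periodic cycle functionals}

The average of $\Jac f^n$ over $\T$ is $1$. So some invariant measure gives $\log\Jac f$ a nonpositive integral. Approximating it by a periodic measure and passing to an iterate, we find a fixed point $p$ with
\begin{equation}\label{dissip}
\Jac f(p)=\Jac g(h(p))\le\theta^{-1/4}.
\end{equation}
In this subsection $p$ is any such point. By \eqref{dissip}, $\mu_1(p)\Lambda<1$ and $\mu_1(p)\Lambda'<1$.

Let $T$ be a continuous function on an open subset of an unstable leaf. We call $T$ \emph{tame} if for every compact subset $D$ there are smooth functions $\tau_n$, defined near $f^nD$, such that
$$|T-\tau_n\circ f^n|\le C\mu_n\quad\text{on }D,$$
and the derivatives of $\tau_n$ of each order are bounded on $f^nD$ independently of $n$.

Smooth functions are tame by (F1). Tameness is also preserved by composition with $\phi_s$. To see this, fix a smooth one dimensional foliation transverse to $E^u$. For large $n$, sliding along it defines a map $\pi_n$ from $f^nD$ to the nearby leaf containing $f^n\phi_sD$. The maps $\pi_n$ have uniformly bounded derivatives, and
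\begin{equation}\label{pi}
d^u\bigl(\pi_n(f^nz),f^n\phi_sz\bigr)\le C\mu_n(z).
\end{equation}
So the functions $\tau_n\circ\pi_n$ serve for $T\circ\phi_s$.

We may take $\tau_n=0$ for small $n$. Put $E_n=\tau_{n+1}\circ f-\tau_n$. On $B(f^nz)$ this function is $O(\mu_n(z))$ and is bounded in every $C^N$. By interpolation, for all $N$ and $\delta>0$, locally uniformly in $z$,
\begin{equation}\label{series}
T=\sum_{n\ge0}E_n\circ f^n,\qquad \|E_n\|_{C^N(B(f^nz))}\le C_{N,\delta}\,e^{\delta n}\mu_n(z).
\end{equation}

\begin{claim}\label{sob}
A tame function $T$ on an open subset of $W$ is differentiable at homoclinic points. If $Y$ is a smooth vector field and $dT(Y)=0$ at all these points, then $T$ is constant along the orbits of $Y$.
\end{claim}

\begin{proof}
Put $G_n(z)=\theta^{n/2}\Jac f^n(z)$. By \eqref{key} and \eqref{series},
$$|d(E_n\circ f^n)|\le CG_n(z)\quad\text{on }B_n(z).$$
Thicken a compact set $D\subset W$ along stable leaves. Then (F1) gives
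$$\int_D\Jac f^n\le C\int_{\T}\Jac f^n\le C.$$
Thus $\sum G_n$ is locally integrable on $W$, and $\alpha=\sum d(E_n\circ f^n)$ is the weak differential of $T$.

Call $z$ \emph{good} if $\sum G_n(z)<\infty$. Almost every point is good, and homoclinic points are good by \eqref{dissip}. The set $B_n(z)$ contains the disc about $z$ of radius $r_n=c\,\theta^{-n}/J_n(z)$, and $r_n/r_{n+1}$ is bounded. If $z$ is good, then on this disc the tail of the series \eqref{series} is $O(\mu_n(z))=o(r_n)$, while its first $n$ terms have Lipschitz constants at most $CG_0(z),\dots,CG_{n-1}(z)$. So $T$ is differentiable at $z$, and $dT(z)=\alpha(z)$.

Some compact segment of $W^s(p)$ meets every $B(x)$. For a good point $z$, choose $z_n\in B_n(z)$ with $f^nz_n$ in this segment. The points $z_n$ are homoclinic and converge to $z$. We have $G_i(z_n)\le CG_i(z)$ for $i\le n$, and $G_i(z_n)\le CG_n(z)\theta^{(i-n)/4}$ for $i>n$. Therefore $\alpha(z_n)\to\alpha(z)$. Hence $\alpha(Y)=0$ almost everywhere. Since $T$ is continuous, it is constant along the orbits of $Y$.
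\end{proof}

The coordinates of $H_\gamma$ and $H_{-\gamma}$ are tame. So $DH_\gamma(p)$ exists and is invertible.

\begin{claim}\label{exp}
Let $\nu\in(\mu_1(p),1/\Lambda)$ be different from all weights, and let $T$ be tame near $p$. There is a polynomial $P$, whose monomials have weight greater than $\nu$, such that
\begin{equation}\label{expansion}
(T-P)\circ f^{-n}=O(\nu^n)
\end{equation}
uniformly on compact subsets of $W$. Moreover $dP(p)=dT(p)$. If $\Jac f^n$ is bounded on $\T$ independently of $n$, then \eqref{expansion} holds in $C^1$.
\end{claim}

\begin{proof}
Fix $\nu_0\in(\mu_1(p),\nu)$. On $B(p)$ we have $E_i=O(\nu_0^i)$ in every $C^N$. Write $E_i=P_i+R_i$, where $P_i$ collects the Taylor monomials of weight greater than $\nu$. For $j\ge0$, in $C^1(B(p))$,
$$P_i\circ f^j=O(\nu_0^i\nu^{-j}),\qquad R_i\circ f^{-j}=O(\nu_0^i\nu^j).$$
For the second estimate, split $R_i$ into finitely many monomials of weight less than $\nu$ and a Taylor remainder of order $d$, where $\theta^d<\nu$. The series $P=\sum_iP_i\circ f^i$ converges, and
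$$\tau_n-P\circ f^{-n}=\sum_{i<n}R_i\circ f^{i-n}-\sum_{i\ge n}P_i\circ f^{i-n}=O(\nu^n)$$
in $C^1(B(p))$. The difference $T\circ f^{-n}-\tau_n=\sum_{i\ge n}E_i\circ f^{i-n}$ is $O(\nu^n)$ on $B(p)$. If $\Jac f^n$ is bounded, then by \eqref{key} and \eqref{series} the same is true of its differential. Shifting $n$ extends these estimates to any compact set.

Finally, let $z$ be near $p$ and let $n$ be the last time at which $f^nz\in B(p)$. Then $d(z,p)\ge c\Lambda^{-n}/n$. So $(T-P)(z)=o(d(z,p))$.
\end{proof}

\begin{claim}\label{zoom}
Suppose that $T=T'\circ h$ on a connected open subset of $W$, where $T$ and $T'$ are tame and nonconstant. Then there is a matching pair of polynomials on $W$ and $W'$.
\end{claim}

\begin{proof}
By Claim~\ref{sob}, $dT\ne0$ at some homoclinic point. Composing with some $H_\gamma$ and subtracting a constant, we arrange that $T(p)=0$ and $dT(p)\ne0$. Apply Claim~\ref{exp} to $T$ and $T'$ with the same $\nu$. We obtain
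$$P\circ f^{-n}-P'\circ g^{-n}\circ h=O(\nu^n).$$
The pairs $(P\circ f^{-n},P'\circ g^{-n})$ lie in a finite dimensional space. Their norms are at least $c\Lambda^{-n}/n$, which is much larger than $\nu^n$. Normalize them and take a limit $(\rho,\rho')$. This pair is nonzero, vanishes at $(p,h(p))$, and satisfies $\rho=\rho'\circ h$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l3}]
One of the functions $\psi=\log\Jac f$ and $\psi=\log J_1$ has nonconstant periodic averages. It is Lipschitz, and it is uniformly smooth along unstable leaves. Put
$$\Delta_\gamma(z)=\sum_{n\in\Z}\bigl(\psi(f^nH_\gamma z)-\psi(f^nz)\bigr),\qquad z\in W.$$
By the Livshits theorem $\Delta_\gamma=\Delta'_\gamma\circ h$. Also
$$\Delta_{\gamma+\delta}=\Delta_\gamma\circ H_\delta+\Delta_\delta,\qquad \Delta_{L\gamma}\circ f=\Delta_\gamma.$$

The function $\Psi=\sum_{n\ge1}(\psi\circ f^{-n}-\psi(p))$ has bounded derivatives of every positive order on $W$. Splitting the sum for $\Delta_\gamma$ at time $n$ gives
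$$\Delta_\gamma(z)=\Psi(f^nH_\gamma z)-\Psi(f^nz)+O(\mu_n(z)).$$
By \eqref{pi}, $\Delta_\gamma$ is tame, with $\tau_n=\Psi\circ\pi_n-\Psi$. So is $\Delta'_\gamma$. In view of Claim~\ref{zoom}, it remains to show that some $\Delta_\gamma$ is not constant.

Otherwise $\gamma\mapsto\Delta_\gamma$ is an $L$-invariant homomorphism $\Z^3\to\R$, so it vanishes. Let $f^nq=q$ and $w\in W\cap W^s(q)$. Then $f^nw=H_\gamma w$ for some $\gamma$, and the sum telescopes:
$$0=\Delta_\gamma(w)=\sum_{i=0}^{n-1}\psi(f^iq)-n\psi(p).$$
This contradicts the choice of $\psi$.
\end{proof}

\subsection{One matching pair is enough}

As in \cite{GRH}, a shortage of matching functions produces a holonomy invariant subfoliation of $W^u$. We then use the density of its leaves, as is done for the weak unstable foliation in \cite{GG}.

\begin{proof}[Proof of Lemma~\ref{l4}]
Choose $p$ as in \eqref{dissip}. Every unstable leaf has the form $\phi_s(W)$, so the given pair yields tame functions on open subsets of $W$ and $W'$. By Claim~\ref{zoom} there is a polynomial matching pair $(\rho,\rho')$.

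Choose a small disc $U\subset W$ with $d\rho\ne0$ on $U$ and $d\rho'\ne0$ on $h(U)$. By (F2) there are smooth coordinates $(\rho,v)$ and $(\rho',v')$ in which $\omega_p=d\rho\wedge dv$ and $h_*\omega_p=d\rho'\wedge dv'$. Here we orient the leaves by means of $h_f$ and $h_g$. Since $h$ preserves the first coordinate, the area and the orientation, it has the form
\begin{equation}\label{shear}
(\rho,v)\mapsto(\rho,v+\xi(\rho))
\end{equation}
with $\xi$ continuous.

\smallskip\noindent\textbf{Case 1.} \emph{There are tame functions $T=T'\circ h$ on $U$ with $\partial_vT\ne0$ at a homoclinic point $H_\gamma p$.}

By \eqref{shear}, $\partial_{v'}T'\ne0$ at the corresponding point. So the maps $(\rho,T)\circ H_\gamma$ and $(\rho',T')\circ H'_\gamma$ have invertible differentials at $p$ and $h(p)$. Claim~\ref{exp}, applied to their components, gives polynomial local diffeomorphisms $P$ and $P'$ with $P'\circ h-P=O(\nu^n)$ on $B_n(p)$. Put $\kappa=(P')^{-1}\circ P$. On $B(p)$,
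$$d^u(g^n\kappa f^{-n},h)=O\bigl(n(\Lambda'\nu)^n\bigr)\to0,$$
and Lemma~\ref{l1} applies.

\smallskip\noindent\textbf{Case 2.} \emph{There are no such functions.}

By Claim~\ref{sob}, every $\rho\circ f^m\circ H_\gamma$ is constant on the level arcs of $\rho$ in $U$. So Lemma~\ref{l2} applies to both $f$ and $g$, with the same functional $b$. Let $b\circ L=\beta b$, where $\beta>1$. We call the level curves of the functions $b_x$ \emph{lines}. Every line is dense in $\T$.

For a small fixed $c_0>0$, consider the strip $|b_x|\le c_0$ in $W^u(x)$. Let $v_x$ be the function on it that satisfies $\omega_x=db_x\wedge dv_x$ and vanishes on the gradient curve of $b_x$ through $x$. Define $v'_x$ in the same way from $h_*\omega_x$ and $b_x\circ h^{-1}$. As in \eqref{shear},
$$v'_x\circ h-v_x=\xi_x\circ b_x,$$
where $\xi_x\in C[-c_0,c_0]$ depends continuously on $x$.

Any two such coordinates differ by a positive factor, which is the same for $f$ and $g$, and by a smooth function of $b_x$. Also $f^*\omega_{fx}=J_1(x)\omega_x$. Therefore
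\begin{align}
\xi_{fx}(a)&=\beta^{-1}J_1(x)\,\xi_x(a/\beta)+r(a),\label{r1}\\
\xi_y(a)&=c\,\xi_x(a+b_x(y))+r(a)\qquad\text{if }d^u(x,y)\le1,\label{r2}
\end{align}
wherever both sides are defined. In these formulas $c$ is bounded away from $0$ and $\infty$, and $r$ stands for functions that are uniformly bounded in every $C^N$.

Take $N$ with $\beta^N>2\max J_1$. Let $[\xi]\in[0,\infty]$ be the $L^\infty$ norm of the $N$-th distributional derivative of $\xi$. It is lower semicontinuous under uniform convergence. We claim that some $[\xi_x]$ is finite on some interval. Then $h$ is $C^{N-1}$ on an open piece of a leaf, and Lemma~\ref{l1} finishes the proof. Suppose the claim is false.

Iterating \eqref{r1} gives
$$\xi_y(a)=c_n(y)\,\xi_{f^{-n}y}(\beta^{-n}a)+r_n(a),\qquad 0<c_n(y)\le\beta^{Nn},\quad [r_n]\le C.$$
Let $x$ and $y$ lie on one line, and apply \eqref{r2} to $f^{-n}x$ and $f^{-n}y$ for large $n$. We obtain $c>0$ such that
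\begin{equation}\label{r3}
[\xi_y-c\,\xi_x]\le C(1+c),
\end{equation}
with $C$ independent of $x$ and $y$. If $c$ could tend to $0$ or to $\infty$, a limit would give a point $z$ with $[\xi_z]<\infty$. So $c$ is bounded away from $0$ and $\infty$. Lines are dense, so \eqref{r3} holds with such a $c$ for all $x,y\in\T$.

Combine this with \eqref{r2}. For all small $a$ we obtain, on $[-c_0/2,c_0/2]$,
$$[\xi_x(\cdot+a)-c(a)\xi_x]\le C,\qquad C^{-1}\le c(a)\le C.$$
Average over $a$ against a smooth nonnegative bump $\chi$, by taking a limit of Riemann sums. This gives $[\xi_x*\chi-\bar c\,\xi_x]\le C$ with $\bar c>0$. The convolution is smooth, so $[\xi_x]<\infty$ on this interval, a contradiction.
\end{proof}

\subsection{Constant Jacobian data}

In this subsection and the next one the Jacobian data are constant. The potentials $\log\mu_1$ and $-\log J_1$ have zero pressure, so the constants are determined by the topological entropy and agree with those of $L$. Thus everything proved so far applies also to the pairs $(f,L)$ and $(g,L)$. We record some consequences.

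By the Livshits theorem $\Jac f^n$ is bounded and $\|A^n\|\le C(\theta/\mu)^n$. The area on $E^u_L$ pulls back to a continuous, leafwise smooth area form $\omega$. It is preserved by $\phi_s$, and $f^*\omega=\mu^{-1}\omega$. In normal coordinates the density of $\omega$ is $f$-invariant, hence constant. By (F2) and (F3), the stable coordinate $s$ of $h_f$ is locally a smooth submersion. So $W^u$ is a smooth foliation.

We have $\mu^n\|A^n\|\,\|(A^n)^{-1}\|\le C\theta^{2n}$. Hence $E^s$ is $C^1$ \cite{HPS}, and so is the generator of $\phi_s$. We write $D\phi_s$ for the derivative along $E^u$. It satisfies
\begin{equation}\label{hol}
D\phi_s(x)=A^n(\phi_sx)^{-1}\,D\phi_{\mu^ns}(f^nx)\,A^n(x).
\end{equation}
Choosing $n$ with $\mu^n|s|\approx1$ shows that, uniformly in $x$,
\begin{equation}\label{sublinear}
\|D\phi_s(x)\|=o(|s|)\qquad(|s|\to\infty).
\end{equation}

Moreover $D\phi_s(x)$ is smooth in $s$, uniformly in $x$. Indeed, for small $s$ replace the middle factor in \eqref{hol} by the orthogonal projection between the two unstable spaces. This gives maps $F_n(s)\to D\phi_s(x)$. We have $F_n^{-1}F_{n+1}=I+A^n(x)^{-1}G_n(\mu^ns)A^n(x)$, where $G_n$ is uniformly smooth and $G_n(0)=0$. The last summand is $O(\theta^{2n})$ together with all its $s$-derivatives.

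\begin{claim}\label{lin}
Let $p$ be a fixed point. Suppose that a direction, constant in normal coordinates, is preserved by $Df$ and by all the matrices $DH_\gamma(p)$. Then $h_f$ is a smooth diffeomorphism.
\end{claim}

\begin{proof}
We have
\begin{equation}\label{coc}
DH_\gamma(H_\delta p)=DH_{\gamma+\delta}(p)\,DH_\delta(p)^{-1}.
\end{equation}
By density, $DH_\gamma$ preserves the direction everywhere. Apply Lemma~\ref{l2} to a nonzero linear function that vanishes on this direction. It shows that $b_p$ and $b$ form a matching pair for $f$ and $L$. Now apply Lemma~\ref{l4}.
\end{proof}

We will read off the holonomies from traces at periodic orbits that shadow homoclinic orbits. A comparison of this kind, for fiber bunched cocycles, is central in \cite{MP}.

In linear coordinates we see that the equation $f^nw=H_\gamma w$ has a unique solution $w_n\in W$, and that $w_n\to p$. Put $\sigma=s(\gamma)/(1-\mu^n)$. Then $q_n=\phi_\sigma(w_n)$ is fixed by $f^n$, and $\phi_\sigma$ conjugates $H_{-\gamma}f^n$ to the restriction of $f^n$ to $W^u(q_n)$. Thus
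\begin{equation}\label{trace}
A^n(q_n)^{-1}\ \text{ is conjugate to }\ Df^n(w_n)^{-1}DH_\gamma(w_n).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l5}]
~

\noindent\textbf{Case 1.} \emph{At every periodic point the two unstable eigenvalues have equal moduli.}

We show that $h_f$ is a smooth diffeomorphism; the same proof applies to $h_g$. If possible, choose $p$ so that its unstable return map is not scalar. In normal coordinates $f=\lambda R$ with $\det R=1$. By \eqref{trace},
$$|\tr(R^{-n}DH_\gamma(w_n))|\le2.$$

Suppose that $R=\pm(I+Z)$ with $Z\ne0$ nilpotent. Dividing by $n$ gives $\tr(Z\,DH_\gamma(p))=0$. So $DH_\gamma(p)$ preserves $\ker Z$, and Claim~\ref{lin} applies.

Otherwise we may take $R$ to be a rotation. If $R\ne\pm I$, let $R^{-n}$ tend to $I$ and to $R$ along subsequences. This bounds the conformal part of $DH_\gamma(p)$ independently of $\gamma$. Since $\det DH_\gamma=1$, it bounds the whole matrix. If $R=\pm I$, then all return maps are scalar, and \eqref{trace} gives $DH_\gamma(p)=\pm I$. In both situations \eqref{coc} shows that the maps $H_\gamma$ are uniformly Lipschitz.

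The metric $d_*(z,w)=\sup_\gamma|H_\gamma z-H_\gamma w|$ is therefore equivalent to the Euclidean metric of the normal coordinates. In linear coordinates it is translation invariant, and $L$ multiplies it by $\lambda=\mu^{-1/2}$. If $L$ had real spectrum, it would have an eigenvector $v$ with eigenvalue $\beta\in(1,\lambda)$. Cutting the segment $[0,v]$ into $\lceil\beta^n\rceil$ equal pieces would give $d_*(0,v)\le C(\beta/\lambda)^n\to0$, which is absurd. So $L$ is conformal on $E^u_L$ for a suitable norm. By homogeneity, $d_*$ is equivalent to this norm.

Thus $h_f|_W$ is bi-Lipschitz. Let $z$ be a point where it is differentiable, and let $\kappa$ be its affine approximation at $z$. The set $B_n(z)$ has diameter $O(\lambda^{-n})$, so $|h_f-\kappa|=o(\lambda^{-n})$ on it. Lemma~\ref{l1} applies to $(f,L)$.

\smallskip\noindent\textbf{Case 2.} \emph{There is a periodic point $p$ with $\lambda<\Lambda$.}

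If possible, choose $p$ nonresonant, that is, with $\log\Lambda/\log\lambda\notin\Z$. Put $T_\gamma=t\circ H_\gamma$. Since $t(w_n)=O(\lambda^{-n})$, we have $\lambda^nDf^n(w_n)^{-1}\to\operatorname{diag}(1,0)$, also in the resonant case. By \eqref{trace},
\begin{equation}\label{tt}
\partial_tT_\gamma(p)=\lim_{n\to\infty}\lambda^n\tr A^n(q_n)^{-1}=\partial_tT'_\gamma(h(p)).
\end{equation}

For $z\in W$ define
$$\mathcal N(z)=\{(v,v')\in T_zW\times T_{h(z)}W':\ dT_\gamma(v)=dT'_\gamma(v')\text{ for all }\gamma\}.$$
This family is invariant under $(f,g)$ and under all $(H_\gamma,H'_\gamma)$. Its dimension is upper semicontinuous and all $\Z^3$-orbits are dense. So the dimension is constant, and $\mathcal N$ is a continuous bundle. By \eqref{tt}, $(\partial_t,\partial_t)\in\mathcal N(p)$. Hence both projections of $\mathcal N(z)$ are nonzero near $p$, and by invariance they are nonzero everywhere.

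Call a pair of $C^1$ functions $(T,T')$ \emph{admissible} if $dT(v)=dT'(v')$ on $\mathcal N$. Admissibility is preserved by linear combinations, by composition with $(f^{-1},g^{-1})$, and by $C^1$ limits. The pair $(t,t)$ is admissible. A nonzero pair $(ct^j,c't^j)$ with $j\ge2$ is not, because it would give $ct^{j-1}=c't^{j-1}\circ h$ near $p$, which is a matching pair.

Let $\Sigma\subset\R^2$ be the span of the vectors $(\partial_uT_\gamma(p),\partial_uT'_\gamma(h(p)))$. By \eqref{tt}, $\dim\mathcal N=3-\dim\Sigma$. Let $(e,e')\in\Sigma$. There is an admissible pair of tame functions that vanish at $p$ and $h(p)$ and have differentials $e\,du$ and $e'du$ there. Apply the $C^1$ version of Claim~\ref{exp} with $\nu$ just below $1/\Lambda$. The resulting polynomials contain only $u$ and the powers $t^j$ with $j\ge2$ and $\lambda^j\le\Lambda$.

No power with $\lambda^j<\Lambda$ occurs. Otherwise take the least such $j$, compose the pair with $(f^{-n},g^{-n})$ and multiply by $\lambda^{jn}$. The limit would be a nonzero admissible pair $(ct^j,c't^j)$. In the resonant case
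$$\Lambda^n\,u\circ f^{-n}=u-nc_0\Lambda^{-1}t^k,$$
so the same argument with the factor $\Lambda^n/n$ gives $ec_0=e'c'_0=0$. Finally, using the factor $\Lambda^n$, we find that
\begin{equation}\label{adm}
(eu+ct^k,\ e'u+c't^k)\quad\text{is admissible}
\end{equation}
for some $c$ and $c'$, which are zero if $p$ is nonresonant.

Suppose that $\Sigma$ is a line spanned by $(e,e')$ with $ee'\ne0$. Replace the coordinates $u$ on $W$ and $W'$ by the two functions in \eqref{adm}. Then $f$ and $g$ are diagonal, and the two dimensional bundle $\mathcal N$ is the graph of the identity matrix. Its invariance is \eqref{same}.

In all other cases $\Sigma=\Sigma_1\times\Sigma_2$, where each factor is $0$ or $\R$. If $\Sigma_1=0$, then all $DH_\gamma(p)$ preserve the direction of $\partial_u$. If $\Sigma_1=\R$ and $p$ is nonresonant, then $(u,0)$ is admissible. The first projection of $\mathcal N$ is then $\R\partial_t$, so this direction is preserved. In either situation $h_f$ is a smooth diffeomorphism by Claim~\ref{lin}. The same reasoning applies to $\Sigma_2$ and $h_g$. This proves the lemma when $p$ is nonresonant.

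It remains to exclude the case where $\Sigma$ is a product and $p$ is resonant. We show that $\lambda$ and $\Lambda=\lambda^k$ would then be the eigenvalues of $L$. This is impossible: the Galois group contains the cycle $\lambda\mapsto\Lambda\mapsto\mu$, which would give $\mu=\Lambda^k>1$.

If $\Sigma_1$ or $\Sigma_2$ is zero, then $f$ or $g$ is smoothly conjugate to $L$, and we are done. Let $\Sigma=\R^2$. The first projection of $\mathcal N$ is an invariant line field on $W$. The flow $\phi_s$ extends it to a continuous $f$-invariant line field $E$ on $\T$. By the choice of $p$, at every periodic point the ratio of the unstable exponents is an integer. This integer is bounded, and the sum of the exponents is constant. So the periodic averages of $\log\|Df|_E\|$ take finitely many values. They are dense in the interval of its integrals over invariant measures, so this interval is the point $\log\lambda$.

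Hence $\|A^n|_E\|\le C_\delta(\lambda e^\delta)^n$ and, since the determinant is known, $\|A^n\|\le C_\delta(\Lambda e^\delta)^n$ for all $\delta>0$. If the endpoints of a curve in $W$ differ by $v$ in linear coordinates, then its $n$-th image has length at least $c|L^nv|-C$. Apply this to an integral curve of $E$ and to arbitrary smooth curves. We find that the unstable moduli of $L$ are at most $\lambda$ and $\Lambda$, respectively. Their product is $\lambda\Lambda$, so equality holds.
\end{proof}

\subsection{Affine structure on the unstable foliation}

We first show that approximate matching pairs produce exact ones. The choice of scale is that of the familiar Zalcman--Brody rescaling argument.

\begin{claim}\label{approx}
Let $\varepsilon_j\to0$. Let $\rho_j$ and $\rho'_j$ be smooth functions on unstable discs of a fixed radius about $y_j$ and $h(y_j)$. Suppose that $|d\rho_j(y_j)|\ge1$, that $|\rho_j-\rho'_j\circ h|\le\varepsilon_j$ wherever both are defined, and that for each $N$ their $C^N$ norms are at most $\varepsilon_j^{-o(1)}$. Then there is a matching pair.
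\end{claim}

\begin{proof}
We may assume that the discs are $B(y_j)$ and $B(h(y_j))$, and that the functions vanish at the centers. We drop the index $j$. Let $M=\max\|Df\|$ and
$$a_n=\|\rho\circ f^{-n}\|_{C^1(B(f^ny))}+\|\rho'\circ g^{-n}\|_{C^1(B(g^nh(y)))}.$$
Then $M^{-n}\le a_n\le\varepsilon^{-o(1)}$. Choose $n_*$ with $M^{-n_*}\approx\varepsilon^{1/2}$, and let $n\in[0,n_*]$ maximize $(2M)^na_n$. The maximum is at least $2^{n_*}$, which is a fixed negative power of $\varepsilon$. It follows that $n\to\infty$ and $a_n\ge c\,\varepsilon^{1/2}$.

Claim~\ref{LY} with $K=4M$ now gives
$$\|\rho\circ f^{i-n}\|_{C^N(B(f^{n-i}y))}\le C_N(2M)^ia_n,\qquad 0\le i\le n,$$
and likewise for $\rho'$. Along a subsequence, the pairs $(\rho\circ f^{-n},\rho'\circ g^{-n})/a_n$ therefore converge to smooth functions defined on whole unstable leaves. The limit is nonzero and vanishes at the centers. It is a matching pair because $\varepsilon/a_n\to0$.
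\end{proof}

\begin{proof}[Proof of Lemma~\ref{l6}]
Identify $T_zW$ with $T_{h(z)}W'$ by means of the coordinates. By \eqref{same}, the flows extend this identification to a continuous isomorphism $\Theta\colon E^u_f\to E^u_g$ over $h$. It intertwines $Df$ with $Dg$ and $D\phi_s$ with $D\phi'_s$.

Call a smooth $1$-form $\eta$ on an open piece of an unstable leaf \emph{coupled} if $\eta=\Theta^*\eta'$ with $\eta'$ smooth. The forms $dt$ and $du$ on $W$ are coupled. Since there is no matching pair, we have the following.
\begin{itemize}
\item[($*$)] If a coupled form is pointwise a linear combination of pointwise independent coupled forms, then the coefficients are locally constant.
\end{itemize}

\smallskip\noindent\textbf{Step 1.} \emph{The flat connection of the coordinates $(t,u)$ extends continuously to all unstable leaves.}

For $x\in W$ and $\eta\in\operatorname{span}_\R(dt,du)$ put
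$$\|\eta\|_x^2=\int_{B(x)}|\eta|^2+\int_{B(h(x))}|\eta'|^2.$$
Let $\mathcal D(x)$ be the Gram determinant of $dt,du$ for this norm. An orthonormal basis satisfies
\begin{equation}\label{wedge}
\eta_1\wedge\eta_2=\pm\mathcal D(x)^{-1/2}\,dt\wedge du.
\end{equation}
Since $dt\wedge du$ is a constant multiple of $\omega$, the function $\mathcal D$ is bounded below.

Suppose that $\mathcal D(f^{-i}x)\le C\mathcal D(x)$ for all $i\ge0$. The norm $\eta\mapsto\|(f^i)^*\eta\|_{f^{-i}x}$ is at least $K_0^{-i}\|\eta\|_x$ for a uniform $K_0$, and its Gram determinant is $\mu^{-2i}\mathcal D(f^{-i}x)$. So it is at most $CK^i\|\eta\|_x$ with $K=K_0/\mu$. Apply Claim~\ref{LY} with a larger base, starting at $f^{-n}x$, and let $n\to\infty$. We obtain
\begin{equation}\label{growth}
\|(f^i)^*\eta\|_{C^N(B(f^{-i}x))}\le C_NK^i\|\eta\|_x,\qquad i\ge0,
\end{equation}
and likewise for $\eta'$. Note that $K$ does not depend on $N$.

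Suppose that $\mathcal D$ is unbounded. Since $\mathcal D(f^{-i}x)\to\mathcal D(p)$, we can choose points $x_j$ with $\mathcal D(x_j)\to\infty$, each of which maximizes $\mathcal D$ on its own backward orbit. Pass to a subsequence with $x_j\to x$ in $\T$. By \eqref{growth} and \eqref{wedge}, orthonormal bases subconverge to coupled forms $\eta_1,\eta_2$ on the whole of $W^u(x)$. They are independent over $\R$, and $\eta_1\wedge\eta_2=0$. By ($*$), some combination $\eta=\eta_1-c\eta_2$ vanishes near a point $y$.

Let $w\in W^u(x)$. Taylor's formula for $(f^i)^*\eta$ at $f^{-i}y$, together with \eqref{growth}, gives $|\eta(w)|\le C_{N,w}K^i\theta^{Ni}$ for all large $i$. Taking $N$ large, we get $\eta\equiv0$, a contradiction.

So $\mathcal D$ is bounded, and \eqref{growth} holds at every $x\in W$. Passing to limits, we find a uniformly smooth and uniformly nondegenerate coupled coframe on $B(x)$ for every $x\in\T$. By ($*$) its real span is unique, so this span depends continuously on $x$. Declare these coframes parallel. Since the leaves are simply connected, we obtain a parallel transport
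$$\Pi(x,y)\colon E^u(x)\to E^u(y),\qquad y\in W^u(x).$$
It is continuous, it is uniformly smooth along the leaves at bounded distances, and it commutes with $Df$. The map $\Theta$ carries it to the analogous transport $\Pi'$.

Define
$$Q(x,y;s)=D\phi_s(y)^{-1}\,\Pi(\phi_sx,\phi_sy)\,D\phi_s(x)\colon E^u(x)\to E^u(y).$$
This is a version of the quadrilateral holonomy of \cite{MP}. It is carried to $Q'$ by $\Theta$, and
\begin{align}
Q(x,z;s)&=Q(y,z;s)\,Q(x,y;s),\label{q1}\\
Q(x,y;s)&=A^n(y)^{-1}\,Q(f^nx,f^ny;\mu^ns)\,A^n(x),\label{q2}\\
Q(x,y;\sigma+s)&=D\phi_\sigma(y)^{-1}\,Q(\phi_\sigma x,\phi_\sigma y;s)\,D\phi_\sigma(x).\label{q3}
\end{align}

\smallskip\noindent\textbf{Step 2.} \emph{$\Pi$ is smooth.}

The pairs $(x,y)$ with $y\in W^u(x)$ form a smooth manifold. Let $a\ge0$ be the supremum of those $r$ for which both $\Pi$ and $\Pi'$ are locally $C^r$. Suppose that $a<\infty$.

Take finite atlases of foliation charts with transverse coordinate $s$. In such a chart $\Pi$ is a matrix function $\Pi_s(x,y)$ of $s$ and of the plaque coordinates of two points. All its derivatives in $(x,y)$ are bounded. By interpolation, $s\mapsto\Pi_s$ is $C^r$ with values in $C^N$, for all $r<a$ and all $N$.

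Fix an integer $m>a+1$, and let $\delta_\varepsilon$ denote the $m$-th difference in $s$ with step $\varepsilon$. Then
$$\|\delta_\varepsilon\Pi_s\|_{C^N}\le\varepsilon^{a-o(1)}$$
for every $N$, and likewise for $\Pi'$. On the other hand, interchanging $f$ and $g$ if necessary, we have
\begin{equation}\label{large}
|\delta_\varepsilon\Pi_s(x,y)|\ge\varepsilon^{a+o(1)}
\end{equation}
along a sequence of $(\varepsilon,s,x,y)$ with $\varepsilon\to0$ and with $y$ within any prescribed distance of $x$. Indeed, otherwise the characterization of H\"older classes by differences makes $\Pi$ and $\Pi'$ of class $C^r$ in $s$ for some $r>a$. They then have regularity greater than $a$ near the diagonal, and by multiplicativity everywhere.

Shift the coordinate $s$ so that the differences are taken at $s=0$. We claim that
\begin{equation}\label{freeze}
\delta_\varepsilon Q(x,y;0)=\delta_\varepsilon\Pi_0(x,y)+O(\varepsilon^{a+1/2}).
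\end{equation}
If $a>0$, choose a positive noninteger $r\in(a-\frac12,a)$, and write $\Pi_s$ as its Taylor polynomial in $s$ plus a remainder $R_s$ with $\|R_s\|_{C^1}\le C|s|^r$. If $a=0$, take $r=0$ and $R_s=\Pi_s$. The curves $\phi_sx$, $\phi_sy$ and the matrices $D\phi_s$ are uniformly smooth in $s$. So the polynomial contributes to $Q$ a uniformly smooth function of $s$. The remainder contributes $R_s(x,y)+O(|s|^{r+1})$. Applying $\delta_\varepsilon$ gives \eqref{freeze}.

For fixed $x$ consider the matrix functions
\begin{align*}
\rho(y)&=\Pi(x,y)^{-1}\,\delta_\varepsilon\Pi_0(x,y),\\
\rho'(y')&=\Theta(x)^{-1}\,\Pi'(h(x),y')^{-1}\,\delta_\varepsilon\Pi'_0(h(x),y')\,\Theta(x).
\end{align*}
Their $C^N$ norms are at most $\varepsilon^{a-o(1)}$. Since $\Theta(x)$ conjugates $\Pi^{-1}Q$ to $(\Pi')^{-1}Q'$, \eqref{freeze} gives $\rho-\rho'\circ h=O(\varepsilon^{a+1/2})$. We have $\rho(x)=0$. So by \eqref{large} some entry of $\rho$ has a derivative of size at least $\varepsilon^{a+o(1)}$ at a point near $x$. After dividing by this size we can apply Claim~\ref{approx}, with error $\varepsilon^{1/3}$. It gives a matching pair, a contradiction. Hence $a=\infty$.

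\smallskip\noindent\textbf{Step 3.} \emph{$Q$ is a polynomial of degree at most one in $s$.}

Let $S_k$ be the supremum of $\|\partial_s^kQ(x,y;0)\|$ over the pairs at distance at most $1$ in linear coordinates. It is finite by Step 2. The spectral radius of $L$ is less than $1/\mu$. So we can fix integers $n$ and $m$ with $m\ge\|L^n\|$ and $\mu^nm\le1/4$.

Cut the linear segment from $f^nx$ to $f^ny$ into $m$ equal pieces. By \eqref{q1}, \eqref{q2} and the Leibniz rule,
\begin{equation}\label{leib}
S_k\le C\mu^{nk}\sum_{k_1+\dots+k_m=k}\frac{k!}{k_1!\cdots k_m!}\,S_{k_1}\cdots S_{k_m}.
\end{equation}
For large $k$, the $m$ terms that contain $S_k$ can be absorbed into the left side. If $S_j\le S_0\tau^j$ for all $j<k$, the remaining terms give
$$S_k\le2CS_0^m(\tau/4)^k\le S_0\tau^k$$
as soon as $k\ge k_0$, where $k_0$ does not depend on $\tau$. Choose $\tau$ large enough for $j<k_0$. By induction $S_k=O(\tau^k)$. Now \eqref{leib} improves this to $S_k=O((\tau/4)^k)$. Repeating, we find that $S_k^{1/k}\to0$.

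By \eqref{q3}, the same bounds hold at all $s$, locally uniformly. So $Q(x,y;\cdot)$ is real analytic and extends to an entire function of exponential type zero. By \eqref{sublinear} it is $o(s^2)$ on the real line. Subtract its Taylor polynomial of degree one and divide by $s^2$. The result has exponential type zero and tends to zero along the real line. By Bernstein's inequality, an entire function of exponential type zero that is bounded on $\R$ is constant \cite{B}. So the result vanishes identically.

\smallskip\noindent\textbf{Step 4.} \emph{A coordinate direction is preserved by all $H_\gamma$.}

On $W$ we have $\Pi=I$, so $Q(x,y;s)=I+sF(x,y)$. Put $F(y)=F(p,y)$. Comparing coefficients in \eqref{q1} gives
$$F(x,y)=F(y)-F(x),\qquad F(y)F(x)=0.$$

Suppose that $F\not\equiv0$. All the matrices $F(y)$ are then multiples of one nilpotent matrix. By \eqref{q2} its kernel is invariant under $\operatorname{diag}(\lambda,\Lambda)$, so it is a coordinate axis. By \eqref{q3},
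$$F(H_\gamma x,H_\gamma y)=DH_\gamma(y)\,F(x,y)\,DH_\gamma(x)^{-1}.$$
Taking $x=p$ and $F(y)\ne0$, we see that $DH_\gamma(p)$ preserves this axis.

Suppose that $F\equiv0$. Taking $s=s(\gamma)$ in the definition of $Q$ shows that $DH_\gamma$ is constant. These matrices commute, so the algebra they generate is $\R I+\R Z$ for some traceless $Z$. This algebra is normalized by $\operatorname{diag}(\lambda,\Lambda)$. Hence $Z$ is diagonal or strictly triangular, and again a coordinate axis is preserved.

By \eqref{same}, the same axis is preserved by all $DH'_\gamma(h(p))$. Claim~\ref{lin} shows that $h_f$ and $h_g$ are smooth diffeomorphisms.
\end{proof}

\subsection{Final remarks}

Three features of dimension three drive the proof. The factor $\theta^n$ in \eqref{key} gives Sobolev regularity of tame functions without bunching. Density of the eigenlines of $L$ forces the shear \eqref{shear} to be smooth. Finally, the product of $\mu$ and the spectral radius of $L$ is less than $1$, which makes $Q$ a polynomial. The second and the third features fail for de la Llave's examples on $\mathbb T^4$ \cite{L}, where the conjugacy is a nonsmooth shear.

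We do not know whether, for arbitrary $C^2$ Anosov diffeomorphisms of $\T$, equality of the periodic eigenvalues makes the conjugacy $C^1$.

\begin{thebibliography}{GRH}

\bibitem[B]{B} R. P. Boas, \emph{Entire functions}, Academic Press, 1954.

\bibitem[DG]{DG} J. DeWitt, A. Gogolev, \emph{Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms}, Geom. Funct. Anal. 34 (2024), 1370--1398.

\bibitem[F]{F} J. Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970.

\bibitem[G]{G} A. Gogolev, \emph{Bootstrap for local rigidity of Anosov automorphisms on the 3-torus}, arXiv:1407.7771.

\bibitem[GG]{GG} A. Gogolev, M. Guysinsky, \emph{$C^1$-differentiable conjugacy of Anosov diffeomorphisms on three dimensional torus}, Discrete Contin. Dyn. Syst. 22 (2008), 183--200.

\bibitem[GRH]{GRH} A. Gogolev, F. Rodriguez Hertz, \emph{Smooth rigidity for very non-algebraic Anosov diffeomorphisms of codimension one}, arXiv:2105.10539.

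\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[J]{J} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[KK]{KK} A. Katok, A. Kononenko, \emph{Cocycles' stability for partially hyperbolic systems}, Math. Res. Lett. 3 (1996).

\bibitem[KS]{KS} B. Kalinin, V. Sadovskaya, \emph{On Anosov diffeomorphisms with asymptotically conformal periodic data}, Ergodic Theory Dynam. Systems 29 (2009).

\bibitem[L]{L} R. de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992), 289--320.

\bibitem[M]{M} A. Manning, \emph{There are no new Anosov diffeomorphisms on tori}, Amer. J. Math. 96 (1974).

\bibitem[MM]{MM} J. M. Marco, R. Moriy\'on, \emph{Invariants for smooth conjugacy of hyperbolic dynamical systems I}, Comm. Math. Phys. 109 (1987).

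\bibitem[MP]{MP} J. Marshall Reber, S. Pavez-Molina, \emph{Local smooth rigidity of Anosov diffeomorphisms in $\T$}, arXiv:2603.29155.

\bibitem[PS]{PS} Ya. Pesin, Ya. Sinai, \emph{Gibbs measures for partially hyperbolic attractors}, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem[S]{S} S. Sternberg, \emph{Local contractions and a theorem of Poincar\'e}, Amer. J. Math. 79 (1957).

\bibitem[W]{W} Z. J. Wang, \emph{Global periodic-data rigidity for irreducible toral automorphisms}, arXiv:2606.29603.

\end{thebibliography}
\end{document}
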